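# Informational variance is the only obstruction to finitary coding below the $d$-th moment

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider two finite-valued i.i.d. fields on $\mathbb Z^d$ of equal entropy. Gabor showed that a finitary factor map between them whose coding radius has a finite $d/2$-moment forces their informational variances to agree. We determine, for every pair of fields and every $s<d$, whether a factor map with a finite $s$-th moment exists: it does if and only if $s<d/2$ or the variances agree. This answers a question of Harvey and Peres in the negative. At $s=d$ new obstructions appear, and we use them to extend Schmidt's theorem to $\mathbb Z^d$.

## 1. Introduction

Let $p,q$ be strictly positive probability vectors on finite alphabets $\mathcal A,\mathcal B$, **with the same entropy $h$**. Put $I_p(a)=-\log p_a$, extended additively to words, and
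$$\mu_k(p)=\sum_a p_aI_p(a)^k,\qquad \beta_p(t)=\sum_a p_a^t .$$
The informational variances agree exactly when $\mu_2(p)=\mu_2(q)$.

A *code from $p$ to $q$* is a finitary factor map $\phi$ from $p^{\mathbb Z^d}$ to $q^{\mathbb Z^d}$. Its coding radius $R=R_\phi$ is the least $N$ such that the input on $B_N=[-N,N]^d$ almost surely determines the output at the origin.

### Previous results

Keane and Smorodinsky [KS] constructed finitary isomorphisms for $d=1$. Following Parry [P], Schmidt [S] proved that if such an isomorphism and its inverse both have finite expected radius, then $p=q$ up to permutation.

Harvey and Peres [HP] proved, for $d=1$, that $\mathbb ER^{1/2}<\infty$ implies $\mu_2(p)=\mu_2(q)$. For each $s<1$ they constructed a special pair $p\ne q$, depending on $s$, that admits an isomorphism with finite $s$-th moments. They asked [HP, last section] whether $\mathbb ER^{1-1/k}<\infty$, for a factor map and an integer $k>2$, implies $\mu_k(p)=\mu_k(q)$.

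Gabor [G] proved for all $d$ that $\mathbb ER^{d/2}<\infty$ implies $\mu_2(p)=\mu_2(q)$, and that exponential tails imply $p=q$ up to permutation. He left open whether Schmidt's theorem extends to $\mathbb Z^d$ under finite $d$-th moments. He also reports there his earlier result that for $d=1$ every pair admits an isomorphism with all moments below $1/2$.

### New results

**Theorem A.** *Let $d\ge1$ and $0<s<d$. A code from $p$ to $q$ with $\mathbb ER^s<\infty$ exists if and only if $s<d/2$ or $\mu_2(p)=\mu_2(q)$.*

Necessity is Gabor's theorem; the contribution here is existence. Thus his exponent $d/2$ is optimal in every dimension, for every pair with different variances. Moreover, his necessary condition is sufficient throughout $[d/2,d)$, which is new also for $d=1$.

**Theorem B.** *If a code from $p$ to $q$ has $\mathbb ER^d<\infty$, then $\beta_p(t)\le\beta_q(t)$ for all real $t$, and $\mu_3(p)=\mu_3(q)$. If there is also such a code from $q$ to $p$, then $p=q$ up to permutation.*

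This contains Schmidt's theorem for $\mathbb Z^d$. The two codes need not be mutually inverse.

**Theorem C.** *Let $k\ge3$. If a code from $p$ to $q$ has $\mathbb ER^s<\infty$ for some $s>d(k-1)/2$, then $\mu_j(p)=\mu_j(q)$ for all $j\le k$. In particular, if $p$ and $q$ together have at most $k+1$ distinct entries, then $p=q$ up to permutation.*

So a single polynomial moment replaces Gabor's exponential tails.

**Example.** Let $p$ have one entry $1/4$ and twelve entries $1/16$. Let $q$ have six entries $1/8$ and eight entries $1/32$. In base 2,
$$\mu_k(q)-\mu_k(p)=\tfrac14(5^k-3\cdot4^k+3\cdot3^k-2^k).$$
This third difference vanishes for $k\le2$ and is positive for $k\ge3$. For this pair, a code with a finite $s$-th moment exists exactly when $s<d$. Taking $d=1$ answers the Harvey–Peres question negatively for every $k\ge3$.

In general, the supremum of the achievable moments is $d/2$ if $\mu_2$ differs, and is $d$ if $\mu_2$ agrees and $\mu_3$ differs. For the remaining distinct pairs it lies in $[d,\infty)$, and we do not determine it. Our codes depend on $s$ and are not claimed to be invertible.

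### Method

We first build randomized block couplings in which few output symbols remain revisable and the input and output carry nearly the same information. Section 2 removes the randomness from such couplings. Sections 3–4 contain the main construction. Sections 5–6 transfer it to $\mathbb Z^d$, and Section 7 proves Theorems B and C.

Markers and the use of an intermediate process come from [KS], and the grouping rule in Section 5 adapts one from [HP]. Section 4 borrows the spirit of Stein's method and of the Calderón–Zygmund decomposition. Section 7 uses Gabor's torus model, together with a counting argument in the spirit of [S].

## 2. Schemes and their derandomization

In Sections 2–4 fix $0<\alpha<1/100$ and $\tau\ge4$. For $\lambda\ge2$, call a pair $(P,Q)$ of laws on finite sets *$\lambda$-tame* if their entropies agree, $I_P$ and $I_Q$ take values in $[1/\lambda,\lambda]$, and $P$ has at most $\lambda$ distinct entries.

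We use the scales
$$M_j=\lceil n_j^\alpha\rceil,\qquad n_{j+1}=M_jn_j .$$
We always assume $n_0\ge\lambda^{C_0}$ for a sufficiently large constant $C_0$. Constants depend only on $\alpha,\tau$ and, in Section 4, on a fixed coin. A quantity at scale $n$ is *negligible* if it is at most $\exp(-n^c)$. In an inductive step we write $n,M,n'$ for $n_j,M_j,n_{j+1}$.

**Definition.** A *scheme* consists of a random triple $(S,U,Y)$ at each scale $n=n_j$. Here $S$ has the law of $I_P(X)$ for $X\sim P^n$, the word $Y$ has law $Q^n$, and $U\subseteq\{1,\dots,n\}$ is a set of *starred* sites. The *record* of the triple is $Z=(S,U,Y|_{U^c})$.

We require that the next triple $(S',U',Y')$ can be coupled with $M$ independent copies $Z^1,\dots,Z^M$ of $Z$, placed on consecutive subblocks, so that
$$S'=\sum_i S^i,\qquad U'\subseteq\bigcup_i U^i,\qquad Y'\text{ agrees with every symbol recorded in the }Z^i .$$
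The scheme has *exponent $\omega$* and *reliability $\tau$* if, at every scale,
$$\mathbb P\big(|U|>n^\omega\ \text{ or }\ |S-I_Q(Y)|>n^\omega\big)\le n^{-\tau}.$$

**Lemma 1.** *Every tame pair has a scheme of exponent $1/2+\alpha$ and any prescribed reliability.*

*Proof.* Take $S,Y$ independent and $U=\varnothing$, and apply Hoeffding's inequality. ∎

**Proposition 2.** *Put $r=\lceil(\tau+1)/\alpha\rceil$. Given a scheme of exponent $0<\omega\le2/3$ and reliability $2r$, there are deterministic maps $\Phi_j$, from input words of length $n_j$ to output words with some symbols replaced by $*$, such that:*

1. *$\Phi_{j+1}(x^1\cdots x^M)$ extends $\Phi_j(x^1)\cdots\Phi_j(x^M)$;*
2. *for $X\sim P^{n_j}$, the word $\Phi_j(X)$ can be randomly completed to a word of law $Q^{n_j}$;*
3. *$\Phi_j(X)$ has at most $3n_j^{\omega+4\alpha}$ stars, except with probability $2n_j^{-\tau}$.*

*Proof.* For discrete random variables, let $\iota(A\mid B)$ denote $-\log\mathbb P(A=a\mid B=b)$ evaluated at $(A,B)$. If $\sum_ae^{-\ell(a,b)}\le1$ for each $b$, then $\mathbb P(\iota(A\mid B)>\ell(A,B)+t)\le e^{-t}$. Hence
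$$\|(\iota(A\mid B)-\ell(A,B))^+\|_r\le r. \tag{2.1}$$

Choose deterministic sets $V_j$ of $\lceil n_j^{\omega+4\alpha}\rceil$ sites, with $V_{j+1}$ contained in the union of the copies of $V_j$. Delete the symbols on $V_j$ from the record, and keep the name $Z$. A parent record still contains all symbols recorded by its children.

There are at most $(n+1)^\lambda$ values of $S$. So $\ell=(\lambda+1+|U|)\log(n+1)$ satisfies $\sum_{S,U}e^{-\ell}\le1$. Both $\ell$ and $S-I_Q(Y)$ have $L^r$ norm at most $n^{\omega+\alpha/2}$. The recorded symbols have information at most $I_Q(Y)-|V_j|/\lambda$. By (2.1),
$$\|(\iota(Z)-S+|V_j|/\lambda)^+\|_r\le\tfrac12n^{\omega+2\alpha}. \tag{2.2}$$

We construct couplings of $X\sim P^n$ with $Z$ in which $I_P(X)=S$. Some inputs are declared *resolved*, and each of these is coupled to a single record. The *label* $\Xi$ of an input is that record if it is resolved, and the input itself otherwise. We maintain
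$$\mathbb P(X\text{ unresolved})\le n^{-\tau},\qquad \|\iota(\Xi\mid Z)\|_r\le n^{\omega+2\alpha}. \tag{2.3}$$
These bounds imply $\mathbb E\,\iota(\Xi\mid Z)\le1/M$. Indeed, resolved inputs contribute at most $n^{-\tau}$, because $f\log(1/f)\le1-f$. Unresolved inputs contribute at most $1/n$, by Cauchy–Schwarz.

For the next scale, take $M$ independent copies of the coupling. Write $X'$, $\mathbf Z$, $\boldsymbol\Xi$ for the tuples of inputs, records and labels. Sample $Z'$ from its conditional law given $\mathbf Z$ in the scheme. Then
$$\iota(\boldsymbol\Xi\mid Z')\le\iota(\mathbf Z\mid Z')+\sum_i\iota(\Xi^i\mid Z^i).$$
Given $Z'$, the pairs $(S^i,U^i)$ determine $\mathbf Z$. So the first term has $L^r$ norm at most $Mn^{\omega+\alpha/2}+r$. For the sum, use Rosenthal's inequality [R] for nonnegative i.i.d. variables:
$$\Big\|\sum_{i\le M}W_i\Big\|_r\le C_r\big(M^{1/r}\|W_1\|_r+M\,\mathbb EW_1\big).$$
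Since $1/r\le\alpha$, we obtain
$$\|\iota(\boldsymbol\Xi\mid Z')\|_r\le\tfrac12n'^{\,\omega+2\alpha}. \tag{2.4}$$
Given $\boldsymbol\Xi$, the input $X'$ is independent of $Z'$, and all its possible values have the same unconditional probability $w=e^{-S'}$.

To start the induction, make $X'$ and $Z'$ conditionally independent given $I_P(X')=S'$, and put $\boldsymbol\Xi=S'$. Then (2.4) and the preceding statement hold trivially.

Now round, separately for each value $\xi$ of $\boldsymbol\Xi$. For each $z$, assign $\lfloor\mathbb P(\xi,z)/w\rfloor$ inputs with label $\xi$ entirely to $z$, and declare them resolved. Lay the remainders, each smaller than $w$, end to end over the remaining inputs. Each remainder meets at most two inputs. This preserves the laws of $X'$ and of $(\boldsymbol\Xi,Z')$, and it does not enlarge the support of $(X',Z')$.

By (2.2), (2.4) and $|V_{j+1}|/\lambda\ge2n'^{\,\omega+3\alpha}$, the unresolved mass is at most
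$$\mathbb E\min\{1,e^{\iota(\boldsymbol\Xi,Z')-S'}\}\le n'^{-\alpha r}+e^{-n'^{3\alpha}}\le n'^{-\tau}.$$
Given $(\boldsymbol\Xi,Z')$, the new label has at most three values. So (2.1) and (2.4) give the second bound in (2.3).

Finally, let $\Phi_j(x)$ have the symbol $b$ at $u$ if every record coupled with $x$ records $b$ at $u$, and $*$ otherwise. Support inclusion gives (1). Sampling $Y$ given $Z$ gives (2). A resolved input has at most $|U|+|V_j|$ stars, which gives (3). ∎

## 3. A resampling lemma

Let $y,\eta$ be independent random variables on a probability space that may carry other variables. Let $\rho$ be the law of $\eta$. Partition the range of $\eta$ into *cells* $\Omega_1,\dots,\Omega_L$ of positive masses $\rho_k$. Put $\underline\rho_k=\min(\rho_k,\rho_{k+1})$, and assume
$$\min\Big(\sum_{i\le k}\rho_i,\ \sum_{i>k}\rho_i\Big)\le CL\,\underline\rho_k\qquad(1\le k<L). \tag{3.1}$$

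If $\eta\in\Omega_k$, choose $J\in\{k-1,k\}$ by a fair coin. Then sample $\eta'$ afresh from $\rho$ conditioned on $\Omega_J\cup\Omega_{J+1}$, where $\Omega_0=\Omega_{L+1}=\varnothing$. Let $\mathcal F$ be generated by $J$ and the original space.

Given $(y,J)$, the variables $\eta,\eta'$ are i.i.d. In particular, $\eta'$ has law $\rho$ and is independent of $y$.

**Lemma 3.** *(a) For bounded $\psi$, the variable $K_\psi=\psi(\eta')-\mathbb E[\psi(\eta')\mid J]$ satisfies*
$$\mathbb E[K_\psi\mid\mathcal F]=0,\qquad \mathbb E[\psi(\eta)-\psi(\eta')+K_\psi\mid y,\eta']=0 .$$

*(b) There is a linear operator $T$ on bounded random variables such that*
$$\mathbb E[Tg\mid\mathcal F]=0,\qquad \mathbb E[g+Tg\mid y,\eta']=\mathbb E[g\mid y],\qquad \|Tg\|_1\le CL\|g\|_1 .$$
*With $F_k=\operatorname{Cov}\big(g,\mathbf 1\{\eta'\in\Omega_1\cup\dots\cup\Omega_k\}\mid y\big)$, it also satisfies*
$$\|Tg\|_\infty\le C\Big(\|g\|_\infty+\max_{k<L}\|F_k\|_\infty/\underline\rho_k\Big)\le C'L\|g\|_\infty .$$

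*Proof.* Part (a) follows from the conditional i.i.d. property.

For (b), let $W=\mathbb E[g\mid y,\eta']-\mathbb E[g\mid y]$, and note that $F_0=F_L=0$. Put $W_0=0$ and
$$W_k=\Big(W+\frac{F_{k-1}}{\rho_k}\Big)\mathbf 1_{\Omega_k}-\frac{F_k}{\rho_{k+1}}\mathbf 1_{\Omega_{k+1}},$$
omitting the last term when $k=L$. For fixed $y$ we have $\int W_k\,d\rho=0$ and $\sum_kW_k=W$.

Set $Tg=-2W_J(y,\eta')$. The first identity follows from $\int W_k\,d\rho=0$. Given $(y,\eta')$ with $\eta'\in\Omega_k$, the index $J$ is uniform on $\{k-1,k\}$. So $\mathbb E[Tg\mid y,\eta']=-W$, which is the second identity. The bounds follow from the formula for $W_k$ and (3.1). ∎

## 4. A scheme for equal variances

Fix a biased coin $\gamma$ on $\{0,1\}$, with $\gamma(1)=a\in(0,1/2)$.

**Proposition 4.** *Let $P=P^\circ\otimes\gamma$ and $Q=Q^\circ\otimes\gamma$ form a $\lambda$-tame pair with equal informational variances. Then there is a scheme of exponent $4\alpha$ and reliability $\tau$, whose initial scale is polynomial in $\lambda$.*

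In the proof, logarithms are to base $(1-a)/a$, so that $I_\gamma(1)-I_\gamma(0)=1$. This changes information only by a constant factor.

The idea is to move the accumulated information mismatch into the number of ones in a fresh batch of coins. On its own, this would correlate those coins with the old output. We cancel the correlation to first order by a change of measure that leaves the law of the records unchanged.

### 4.1. The induction hypothesis

Each site has a data coordinate and a coin coordinate. We star coordinates. At the end, a site is starred if either of its coordinates is.

At scale $n$, a deterministic set of coins is *passive*. Passive coins have output equal to input, are starred independently with probability $n^{3\alpha-1}$, and are independent of everything else. All other coordinates are *active*.

For the rest of this section, $(S,U,Y)$ and its record $Z$ refer to the active coordinates. Both $S$ and $Y$ will have exactly their prescribed laws. Put
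$$D=S-I(Y),\qquad m=n^\alpha,\qquad \Lambda=n^{\alpha^2/20},\qquad \kappa=\sqrt n/\Lambda^6 .$$
Thus $|D|\le n^2$. At the next scale,
$$m'\ge\Lambda^{20}m,\qquad \kappa'\ge\sqrt{n'}/\Lambda^7 .$$
Fix a constant $A$ with $\Lambda^A\ge n^{20+2\tau}$.

Call a pair $(f,K)$ of bounded random variables *balanced* if
$$\mathbb E[K\mid Z]=0,\qquad \mathbb E[f+K\mid Y]=0 .$$
Its *size* is $\max(\|f\|_\infty/m,\ \|K\|_\infty/\kappa)$. We maintain the following.

**(I)** *There is $K$ with $|K|\le n^3$ such that $(D,K)$ is balanced. For every $t\ge\Lambda$ there is a balanced pair $(f_t,K_t)$ of size at most $t$ with*
$$\|D-f_t\|_1+\|K-K_t\|_1\le t^{-A}.$$

For $t\ge n^3$ we may take $(f_t,K_t)=(D,K)$, so only $t\le n^3$ needs checking.

Equality of variances enters the inductive step through one identity. Balancedness gives $\mathbb E[KS]=0$ and $\mathbb E[KI(Y)]=-\mathbb E[DI(Y)]$. Also $\mathbb ES^2=\mathbb EI(Y)^2$. Hence
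$$\mathbb E[KD]=\mathbb E[DI(Y)]=-\tfrac12\mathbb ED^2. \tag{4.1}$$

### 4.2. The initial scale

Make $\lfloor n/2\rfloor$ coins passive, and star all active coordinates. The common variance $\sigma^2$ of $S$ and $I(Y)$ lies between $cn$ and $C\lambda^2n$.

The Komlós–Major–Tusnády theorem [KMT] couples the empirical distribution function $F_n$ of $n$ independent uniform variables with a Brownian bridge $\mathsf B$ so that
$$\mathbb P\Big(\sup_t|n(F_n(t)-t)-\sqrt n\,\mathsf B(t)|>C\log n+x\Big)\le Ce^{-cx},$$
with absolute constants. The information of one coordinate is a monotone function of a uniform variable, of total variation at most $C\lambda$. Integrate by parts, treating data and coins separately. This couples each of $S$ and $I(Y)$ with a standard Gaussian $G$ so that it is within $\Lambda/2$ of $\mathbb ES+\sigma G$, outside a negligible event.

Let $\eta=(G,Y^0)$ have the output coupling, and sample $S$ given $G$ from the input coupling. Divide an interval $[-\Lambda_*,\Lambda_*]$, with $\Lambda\le\Lambda_*\le\Lambda+1$, into pieces of length $m/\sigma$. These pieces and the two remaining half-lines define the cells, according to the value of $G$. There are $L\le\Lambda^2\sqrt n/m$ cells. Condition (3.1) follows from the Gaussian tail bound, since $\Lambda m/\sigma\le1$.

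Resample as in Section 3, with $y$ trivial, to get $\eta'=(G',Y)$. This defines the triple.

Let $\psi(\eta)$ be $\sigma$ times $G$ clipped to $[-\Lambda_*,\Lambda_*]$, and put $g=D-\psi(\eta)+\psi(\eta')$. Then $\mathbb Eg=0$, and $|g|\le\Lambda$ outside a negligible event. Let $\tilde g$ be $g\mathbf 1_{\{|g|\le\Lambda\}}$ minus its mean. For $t\le n^3$ take
$$K=Tg+K_\psi,\qquad (f_t,K_t)=\big(\tilde g+\psi(\eta)-\psi(\eta'),\ T\tilde g+K_\psi\big).$$
By Lemma 3 both pairs are balanced, $|K|\le n^3$, and the $L^1$ error is negligible. Moreover $|f_t|\le4m$ and $|K_t|\le CL\Lambda+2m\le\kappa$. This proves (I).

### 4.3. Splitting the old mismatch

Take $M$ independent copies of the model, and write $\mathbb E_0$ for expectation under their product law. Let $e$ denote all their active variables, and let $y$ and $z$ be the tuples of active outputs and records.

If $(f,K)$ is balanced and each bounded coefficient $c_i$ depends only on copies before $i$, then $\sum_ic_i(f^i,K^i)$ is balanced with respect to $(z,y)$. This follows from independence.

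Let $c_i=1$ if all partial sums of $(f_\Lambda^l,K_\Lambda^l)$ before index $i$ are bounded in absolute value by $\Lambda^2\sqrt M\,(m,\kappa)$, componentwise. Otherwise let $c_i=0$. Put $(f^\flat,K^\flat)=\sum_ic_i(f^i_\Lambda,K^i_\Lambda)$. This pair is balanced, and
$$|f^\flat|\le H:=2\Lambda^2\sqrt M\,m,\qquad |K^\flat|\le2\sqrt{n'}/\Lambda^4. \tag{4.2}$$
Balanced pairs have mean zero. So by Hoeffding's inequality, all $c_i$ equal 1 outside a negligible event.

We claim that $\Gamma=\mathbb E_0[K^\flat f^\flat\mid y]$ satisfies
$$|\Gamma|\le m\sqrt{n'}/\Lambda^2\quad\text{outside a negligible event}. \tag{4.3}$$
Replacing every $c_i$ by 1 changes $\Gamma$ negligibly in $L^1$. The off-diagonal terms then total at most $M^2\Lambda^2m^2$, because $|\mathbb E[K_\Lambda\mid Y]|=|\mathbb E[f_\Lambda\mid Y]|\le\Lambda m$.

The diagonal terms $\mathbb E[K^i_\Lambda f^i_\Lambda\mid Y^i]$ are independent and bounded by $\Lambda^2m\kappa$. By (4.1) and (I), their means have absolute value at most $\Lambda^2m^2$. By Hoeffding's inequality, their sum is within $\Lambda^3\sqrt M\,m\kappa=m\sqrt{n'}/\Lambda^3$ of its mean, outside a negligible event. This proves (4.3).

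The remainder
$$(f^\sharp,K^\sharp)=\sum_i(D^i,K^i)-(f^\flat,K^\flat)$$
is balanced. For each integer $s\in[\Lambda,n^4]$ we approximate it as follows. Put
$$\zeta_i=|f^i_s-f^i_\Lambda|/m+|K^i_s-K^i_\Lambda|/\kappa,$$
$$(f_s^\sharp,K_s^\sharp)=\sum_i\mathbf 1\Big\{\sum_{l<i}\zeta_l\le\Lambda s\Big\}\,(f^i_s-f^i_\Lambda,\ K^i_s-K^i_\Lambda).$$
Since $\zeta_i\le4s$, this balanced pair has size at most $(\Lambda+4)s$. Since also $\mathbb E_0\zeta_i\le1/M$, we have $\mathbb E_0\exp(\sum_i\zeta_i/4s)\le C$. Thus all the indicators equal 1 outside a negligible event, and
$$\|f^\sharp-f^\sharp_s\|_1+\|K^\sharp-K_s^\sharp\|_1\le Ms^{-A}+\text{negligible}. \tag{4.4}$$

Define
$$\pi=\min\big\{1,\ \max(|K^\sharp|,\max_s|K_s^\sharp|)\big\}.$$
Each variable in the maximum has $L^1$ norm at most $3M\Lambda^{-A}$. Hence
$$\mathbb E_0\pi\le n^{-10-2\tau}. \tag{4.5}$$

### 4.4. The reservoir and the change of measure

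Activate a fixed half of the passive coins, rounded down. Call these $\nu$ coins the *reservoir*. At step $j$ we have $\nu\ge n'/2^{j+3}\ge n'/\Lambda^2$. Let $N$ be the number of ones in their input, and put
$$\varepsilon=\Lambda^2/\sqrt{n'},\qquad b=\lceil\Lambda^{15}m\rceil .$$
Choose an integer interval $\mathcal W=[k_-,k_+]$, with $k_\pm=a\nu\pm\Lambda\sqrt\nu+O(b)$, consisting of $L$ cells of length $b$. Our parameters satisfy
$$L\le\frac{3\sqrt{n'}}{\Lambda^{14}m},\qquad 1\le\frac Hb\le\frac{2\sqrt M}{\Lambda^{13}},\qquad \varepsilon H^2\le1,\qquad \varepsilon|K^\flat|\le\frac2{\Lambda^2}. \tag{4.6}$$

Let $\rho$ be the law of $N$ conditioned on $\mathcal W$, with distribution function $\Psi$. Within $\mathcal W$,
$$\frac{\rho(k-1)}{\rho(k)}=\frac{k(1-a)}{(\nu-k+1)a}=1+O(\varepsilon), \tag{4.7}$$
and this ratio has increments $O(\varepsilon^2)$. Unimodality and (4.7) give (3.1).

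Let $\rho_*=\max(\rho(k_-),\rho(k_+))$. Define
$$\Theta(k)=-c\,(\rho(k)-\rho_*)^+,\qquad \vartheta(k)=\frac{\Theta(k)-\Theta(k-1)}{\rho(k)}\quad(k\in\mathcal W),$$
where $c$ is chosen so that $\sum_k\Theta(k)=-1$. Then $c-1$ is negligible. Since $\Theta$ vanishes at and beyond $k_\pm$, (4.7) and summation by parts give
$$|\vartheta|\le C\varepsilon,\qquad \sum_k\vartheta(k)\rho(k)=0,\qquad \sum_kk\,\vartheta(k)\rho(k)=1. \tag{4.8}$$

Given $N=k\in\mathcal W$, the numbers of starred zeros and starred ones in the reservoir are binomial, with means at least a constant times $n^{3\alpha}$. Both are at least $n^{2\alpha}$ with probability at least $1-e^{-\Lambda}$. Using extra randomness, shrink this event to an event $\mathcal G\subseteq\{N\in\mathcal W\}$, invariant under permutations of the reservoir, such that $\mathbb P_0(\mathcal G\mid N=k)=1-e^{-\Lambda}$ for all $k\in\mathcal W$. Then $\mathcal G^c$ is negligible, and $N$ has law $\rho$ given $\mathcal G$.

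Now change the measure by the density
$$1+\mathbf 1_{\mathcal G}\,\vartheta(N)K^\flat\in[1/2,3/2].$$
Because $\mathbb E_0[K^\flat\mid z]=0$, **the joint law of $z$, the passive coins, their stars and $\mathcal G$ is unchanged**. In particular, the full records of the subblocks are still independent with their correct laws. By (4.8), the law of $e$ is also unchanged, both on $\mathcal G$ and off it.

### 4.5. Moving the count

In this subsection we condition on $\mathcal G$. Let $\varphi=\lfloor f^\flat\rfloor$ and $\tilde N=N+\varphi$. The distribution function of $\tilde N$ given $y$ is
$$F(k)=\mathbb E_0[\Psi(k-\varphi)+K^\flat\Theta(k-\varphi)\mid y].$$
Choose $u$ uniformly in $(F(\tilde N-1),F(\tilde N)]$, and let $N_1=\min\{k:\Psi(k)\ge u\}$. Then $N_1$ has law $\rho$ and is independent of $y$.

Put $g=f^\flat+N-N_1$. We claim that
$$|N_1-N|\le CH\ \text{ a.s.},\qquad \mathbb E[g\mid y]=0,\qquad |g|\le\Lambda m\ \text{ outside a negligible event}. \tag{4.9}$$

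*First claim.* Given $y$, the distribution function of $N$ is $\Psi+\Theta\,\mathbb E_0[K^\flat\mid y]$. Here $|\Theta|\le2\rho$ and $|\mathbb E_0[K^\flat\mid y]|=|\mathbb E_0[f^\flat\mid y]|\le H$. Together with (4.7), this gives
$$\Psi(k-CH)\le F(k)\le\Psi(k+CH)\quad\text{for all }k .$$
Near the ends of $\mathcal W$, one uses also that a distribution function lies in $[0,1]$. The claim follows.

*Second claim.* By (4.8), $\mathbb E[N-N_1\mid y]=\mathbb E_0[K^\flat\mid y]=-\mathbb E[f^\flat\mid y]$.

*Third claim.* Suppose $|k-a\nu|\le\Lambda\sqrt\nu/2$. Then $\Theta(k)=-\rho(k)$ up to a negligible relative error. By (4.7) and the bound on its increments,
$$\Psi(k-\varphi)=\Psi(k)-\varphi\rho(k)+O(\varepsilon H^2)\rho(k),$$
$$\Theta(k-\varphi)=\Theta(k)-\varphi\,\vartheta(k)\rho(k)+O(\varepsilon^2H^2)\rho(k).$$
Using (4.6), we get
$$\frac{F(k)-\Psi(k)}{\rho(k)}=-\mathbb E_0[f^\flat+K^\flat\mid y]-\vartheta(k)\Gamma+O(1).$$
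The first term vanishes, and the second is $O(m)$ whenever (4.3) holds. In that case $\Psi(k-Cm)\le F(k)\le\Psi(k+Cm)$. Outside a negligible event this applies to $k=\tilde N-1$ and $k=\tilde N$, and gives $|N_1-\tilde N|=O(m)$. This proves (4.9).

### 4.6. The new triple

On $\mathcal G$, resample $\eta=N_1$ as in Section 3 to obtain $\eta'=N'$. Then
$$|N'-N|\le CH\le n^{2\alpha}. \tag{4.10}$$
Change the reservoir count from $N$ to $N'$ by flipping uniformly chosen starred coins of the appropriate value. Off $\mathcal G$, flip nothing and put $N'=N$. The new active output $Y'$ consists of $y$ and this reservoir word.

Both on $\mathcal G$ and off it, $N'$ is independent of $y$ and has the same conditional law as $N$. By permutation symmetry, the reservoir word is uniform among words with $N'$ ones, even given $e,N,N_1,J$ and $\mathbf 1_{\mathcal G}$. So $Y'$ has exactly the required product law.

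Let $S'$ be $\sum_iS^i$ plus the information of the reservoir input. Sample $\chi\in\{0,1\}$ with conditional mean $\pi$. The new active stars are the starred reservoir coins, together with all old active stars if $\chi=1$ or $\mathcal G$ fails. Thin the stars of the remaining passive coins to density $n'^{\,3\alpha-1}$.

The compatibility conditions of a scheme now hold. By (4.5) and Chernoff's bound, the total number of stars is at most $n'^{\,4\alpha}$, except with probability $n'^{-\tau}/2$.

### 4.7. Restoring (I)

It suffices to balance conditionally on $\mathcal G$ and on $\mathcal G^c$.

On $\mathcal G^c$ we have $D'=\sum_iD^i$. There we take $K'=\sum_iK^i$ and let all approximating pairs be zero. This costs a negligible $L^1$ error.

On $\mathcal G$,
$$D'=(N_1-N')+g+f^\sharp .$$
The new record $Z'$ is $\mathcal F$-measurable in the notation of Section 3. By the symmetry noted above, it suffices to check the second balance identity given $(y,N')$. We treat the three terms in turn.

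**The term $N_1-N'$.** Lemma 3(a) balances it. Both components are bounded by $2b$, so the pair has size at most 1 at the new scale.

**The term $g$.** By (4.9), the pair $(g,Tg)$ is balanced. Let $\tilde g$ be $g\mathbf 1_{\{|g|\le\Lambda m\}}$ minus its conditional mean given $y$. The balanced pair $(\tilde g,T\tilde g)$ approximates $(g,Tg)$ with negligible error. It has size at most 1 at the new scale, since $2\Lambda m\le m'$ and $CL\Lambda m\le\kappa'$.

**The term $f^\sharp$.** Let $(f,K)$ be $(f^\sharp,K^\sharp)$ or one of the $(f^\sharp_s,K^\sharp_s)$. With $0/0=0$, put
$$\hat K=\frac{\chi K}{\pi\,(1+\vartheta(N)K^\flat)},\qquad \mathcal L(f,K)=\hat K+T(f+\hat K).$$
Integrating against $\hat K$ is the same as setting $\chi=1$ and integrating against $K$ under the unchanged measure, with the same subsequent random steps. In particular,
$$\|\hat K\|_1=\|K\|_1,\qquad \mathbb E[f+\hat K\mid y]=0,\qquad |\hat K|\le2\max(1,\|K\|_\infty),$$
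where the last bound uses the definition of $\pi$.

When $\chi=1$, the record $Z'$ is a function of $z$ and of the reservoir input and stars. Therefore $\mathbb E[\hat K\mid Z']=0$. By Lemma 3(b), the pair $(f,\mathcal L(f,K))$ is balanced.

To bound $T\hat K$, let $k$ be the right endpoint of a cell. Under the unchanged measure, $N\sim\rho$ is independent of $e$. Hence
$$\operatorname{Cov}(\hat K,\mathbf 1_{\{N'\le k\}}\mid y)=\mathbb E_0\big[K(\mathbf 1_{\{N'\le k\}}-\mathbf 1_{\{N\le k\}})\mid y\big].$$
By (4.10) and (4.7), this is at most $CH\rho(k)\|K\|_\infty$ in absolute value. The two cells adjacent to this endpoint have masses comparable to $b\rho(k)$. So Lemma 3(b) yields
$$\|\mathcal L(f,K)\|_\infty\le CL\|f\|_\infty+C\frac Hb(1+\|K\|_\infty). \tag{4.11}$$
By (4.6), a pair of size at most $x\ge1$ at the old scale becomes a pair of size at most $Cx/\Lambda^7$ at the new scale. The map $\mathcal L$ is linear, with $L^1$ operator norm at most $CL$.

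**Conclusion.** Add the three exact pairs to get a balanced pair $(D',K')$. Since $|f^\sharp|\le2Mn^2$ and $|K^\sharp|\le2Mn^3$, (4.11) gives $|K'|\le CM^{3/2}n^3\le n'^{\,3}$.

For $\Lambda'\le t\le n'^{\,3}$, take $s=\lceil\Lambda t\rceil$ and add the three approximating pairs. The size is at most $2+Ct/\Lambda^5\le t$. By (4.4), the error is at most
$$CLM(\Lambda t)^{-A}+\text{negligible}\le t^{-A}.$$
Thus (I) holds at the new scale.

Finally, (I) gives $\mathbb P(|D|>\Lambda m+1)\le\Lambda^{-A}$, and passive coins contribute no mismatch. Discarding the initial scale, where all active coordinates were starred, proves Proposition 4. ∎

## 5. From blocks to $\mathbb Z^d$

Call a set $W$ of words of length $k$ *non-overlapping* if no nonempty proper suffix of a word in $W$ is a prefix of a word in $W$. In an i.i.d. field, let $\xi$ be the set of starting points of horizontal occurrences of $W$, and suppose $\delta=\mathbb P(0\in\xi)\in(0,1)$.

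Each $u\in\xi$ begins a *tile*, which ends just before the next point of $\xi$ in its row. Write its length as $k+\ell(u)$. Given $\xi$, attach independent marks with laws $P_{\ell(u)}$ to the tiles.

**Proposition 5.** *Suppose each pair $(P_\ell,Q_\ell)$ is $(\ell+2)^C$-tame. Let $\theta<1/2$; or let $\theta<1$, if all these pairs satisfy the hypotheses of Proposition 4 with the same coin. For every $\tau>d$ there is an equivariant map that keeps $\xi$, produces conditionally independent marks with laws $Q_{\ell(u)}$, and satisfies*
$$\mathbb P\big(\#\{v\in B_N:R(v)>N/2\}>N^{d(1-\theta)}\big)=O(N^{-\tau}). \tag{5.1}$$
*Here $R(v)$ is the least radius such that the marked tiles contained in $v+B_{R(v)}$ determine the tile of $v$ and its new mark.*

*Proof.* We may assume $\theta>0$. Let $\omega=1/2+\alpha$ or $\omega=4\alpha$, according to the case, with $\alpha$ so small that $\omega+9\alpha<1-\theta$. For each $\ell$, take the maps of Proposition 2, with a large parameter $\tau_1$ in place of $\tau$ and with $n_0$ polynomial in $\ell+2$.

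*Clusters.* Call $u$ an *$s$-centre* if $u,u+ke_1,\dots,u+(s-1)ke_1\in\xi$. This has probability $\delta^s$. Each $s$-centre points to the nearest $(s+1)$-centre, with ties broken lexicographically. An *$s$-cluster* is the set of points of $\xi$ whose pointers lead to a given $s$-centre. The clusters form nested partitions of $\xi$.

Given $N$, let $s=O(\log N)$ be least with $\delta^s\le N^{-d(1-\alpha)}$, and put $r=\lceil N^{1-\alpha/2}\rceil$. The events defining $s$-centres split into $ks$ independent families. By Chernoff bounds, the following hold except with probability smaller than every power of $1/N$:

- every ball of radius $r$ centred in $B_{2N}$ contains an $s$-centre;
- $B_{2N}$ contains at most $N^{2d\alpha}$ $s$-centres;
- every tile meeting $B_{2N}$ has length at most $\log^2N$.

On this event, a pointer of level below $s$ with an endpoint in $B_{3N/2}$ has length at most $3r$. For outgoing pointers this is immediate. For a longer incoming pointer, a ball of radius $r$ centred on it at distance about $2r$ from its target would contain a closer target.

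Thus the $s$-cluster of the tile of any $v\in B_N$, with all its subclusters, lies within distance $O(sr)=o(N)$ of $v$ and is determined by $\xi$ within such a distance. By Borel–Cantelli, all clusters are almost surely finite.

*Groups.* At stage $s=1,2,\dots$, work in each $s$-cluster and with each $\ell$ separately. In lexicographic order, combine ungrouped points $n_0$ at a time into groups of level 0. Then, successively for $j=0,1,\dots$, concatenate maximal groups of level $j$, $M_j$ at a time, into groups of level $j+1$. Apply $\Phi_j$ to the marks of every group of level $j$.

The grouping depends only on $\xi$ and is equivariant. By Proposition 2(1), assigned marks never change.

*Counting.* Consider the stage $s$ chosen above, on the event above. For each cluster and each $\ell$, there are fewer than $n_0$ ungrouped points. There are fewer than $M_j=O(N^{d\alpha})$ maximal groups at each of $O(\log N)$ levels. So at most $N^{4d\alpha}$ points and maximal groups are relevant to $B_N$.

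A group of size at most $N^{d\alpha}$ has at most that many unassigned marks. A larger group has $O(N^{d(\omega+4\alpha)})$ of them, except with conditional probability $2N^{-d\alpha\tau_1}$. Each mark concerns at most $\log^2N$ sites. A union bound proves (5.1) when $\tau_1$ is large.

By stationarity and this count, every mark is almost surely eventually assigned. Given $\xi$, Proposition 2(2) completes the output of each stage to the desired product law. Hence the limiting output has that law. ∎

## 6. Proof of Theorem A

Only existence remains to be proved. If $p$ and $q$ are both uniform, they agree up to permutation. We construct an intermediate field $X^*$ assuming that $q$ is not uniform. If only $p$ is non-uniform, exchange their roles in the construction; Proposition 5 applies in either direction.

### 6.1. The intermediate field

For letters $a\ne b$ and $k\ge10$, the words $a^{k-5}b\,u\,b$ with $u\in\{a,b\}^3$ form a non-overlapping set.

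In $\mathcal B$, choose a most likely letter $a$ and a letter $b$ with $q_b<q_a$. Let
$$W'=\{a^{k-5}b\,u\,c\,b:\ u\in\{aa,ab,bb\},\ c\in\{a,b\}\}.$$
These words have probabilities $\zeta x_iq_c$, where $\zeta=q_a^{k-5}q_b^2$ and $(x_1,x_2,x_3)=(q_a^2,q_aq_b,q_b^2)$.

In $\mathcal A$, choose a least likely letter $a'$ and another letter $b'$, of different probability if possible. Let $W=\{w_1,w_2\}$ consist of the words $a'^{\,k-5}b'\,u\,b'$ with $u\in\{a'a'a',a'a'b'\}$.

Put $x'_{3+i}=p(w_i)/(\zeta q_a)$ for $i=1,2$. Since $p_{a'}\le e^{-h}<q_a$, these numbers tend to 0 as $k\to\infty$. For large $k$, the inverse function theorem gives positive $x_1',x_2',x_3'$ with
$$\sum_{i=1}^5x_i'(\log x_i')^j=\sum_{i=1}^3x_i(\log x_i)^j\qquad(j=0,1,2). \tag{6.1}$$
Indeed, the Jacobian at $(x_1,x_2,x_3)$ reduces to a Vandermonde matrix in the distinct numbers $\log x_i$. Fix such a $k$.

Form $X^*$ from the $q$-field by replacing each occurrence of $W'$, independently, by a *label* $(i,c)\in\{1,\dots,5\}\times\{a,b\}$. The label is chosen proportionally to its *weight* $\zeta x_i'q_c$, and is written on the $k$ sites using new symbols $(i,c,1),\dots,(i,c,k)$.

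### 6.2. Comparing $X^*$ with the $q$-field

Use the tiles defined by $W'$. The mark of a tile is its word of $W'$ or its label, and the rest of the tile is copied. By (6.1), the two mark laws have equal entropy and informational variance. They share the biased coin proportional to $(q_a,q_b)$. So Proposition 5 applies with any $\theta<1$.

### 6.3. Comparing $X^*$ with the $p$-field

In the $p$-field, use the tiles defined by $W$. In $X^*$, begin tiles at the *special* labels $(4,a)$ and $(5,a)$, whose weights are $p(w_1)$ and $p(w_2)$. Call the part of a tile after its first $k$ sites its *filler*.

In both fields, the rows are independent stationary concatenations of i.i.d. tiles. The probability of a tile is the product of the weights of its letters and labels, where the weight of a letter is its probability.

Let $F_t(z)=\sum_f\operatorname{weight}(f)^tz^{|f|}$, summed over fillers of the $p$-field. Put $w(t)=p(w_1)^t+p(w_2)^t$. Every word decomposes uniquely at its occurrences of $W$. So, as formal power series,
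$$\frac1{1-z\beta_p(t)}=\frac{F_t(z)}{1-w(t)z^kF_t(z)},\qquad\text{that is,}\qquad F_t(z)=\frac1{1-z\beta_p(t)+w(t)z^k}.$$
Apply the same formula to $W'$, and then concatenate its fillers using non-special labels. For $X^*$ this gives
$$F_t^*(z)=\frac1{1-z\beta_q(t)+(w(t)+\Delta(t))z^k},\qquad \Delta(t)=\zeta^t(q_a^t+q_b^t)\Big(\sum_ix_i^t-\sum_ix_i'^{\,t}\Big).$$

By (6.1), $\Delta(t)=O(|t-1|^3)$. Thus the coefficients of $z^\ell$ in $F_t$ and $F^*_t$ agree at $t=1$, and so do their first derivatives in $t$. If $\mu_2(p)=\mu_2(q)$, their second derivatives agree too.

Consequently the two tile-length processes have the same law. For every $\ell$, the conditional laws of a filler of length $\ell$ have the same entropy. They also have the same informational variance if $\mu_2(p)=\mu_2(q)$.

Take the whole content of a tile as its mark. Given $\ell$, it consists of the filler and an independent coin proportional to $(p(w_1),p(w_2))$. Its information lies between a positive constant and $C(\ell+1)$, and takes polynomially many values. So the pairs are $(\ell+2)^C$-tame.

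Proposition 5 therefore applies with any $\theta<1/2$. If the variances agree, then $p$ is also non-uniform, so the coin is biased and any $\theta<1$ is allowed.

### 6.4. Composition

We now have codes $\phi$ from the $p$-field to $X^*$, and $\psi$ from $X^*$ to the $q$-field. Let $\theta_1,\theta_2$ be their exponents in (5.1). Their coding radii exceed the radii in Proposition 5 by at most $k$. By stationarity,
$$\mathbb P(R_\phi>N)=O(N^{-d\theta_1}),\qquad \mathbb P(R_\psi>N)=O(N^{-d\theta_2}).$$

Let $G_N=\#\{v\in B_N:R_\psi(v)\ge|v|_\infty\}$. Apply (5.1) on the dyadic shells beyond radius $N^{1-\theta_2}$, and use the trivial bound inside that radius. For $\tau$ large, this gives $G_N\le CN^{d(1-\theta_2)}$ except with probability $O(N^{-2d})$.

If $R_{\psi\circ\phi}(0)>2N$, then either $R_\psi(0)>N$, or some $u$ with $|u|_\infty\le R_\psi(0)\le N$ has $R_\phi(u)>N$. Translating $u$ to the origin and summing over $u$,
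$$\mathbb P(R_{\psi\circ\phi}>2N)\le\mathbb P(R_\psi>N)+\mathbb E\big[G_N\mathbf 1_{\{R_\phi(0)>N\}}\big]=O\big(N^{-d(\theta_1+\theta_2-1)}\big).$$
We can always make $\theta_1+\theta_2-1$ arbitrarily close to $1/2$. If the variances agree, we can make it arbitrarily close to 1. This proves Theorem A. ∎

## 7. Rigidity

Let $X$ be the input field and $Y=\phi(X)$. For every configuration $x$, let $R_u(x)$ be the least radius of a pattern of $x$ around $u$ that almost surely determines the output at $u$. When it is finite, let $\phi(x)_u$ be that output.

Let $x$ be periodic, with a fundamental cube of side $N>2r$ and volume $V=N^d$. Summing over that cube, put
$$\mathcal D(x)=\sum_u\big(I_p(x_u)-\mathbf 1_{\{R_u(x)\le r\}}I_q(\phi(x)_u)\big).$$
Gabor's lemma [G, Lemma 2.3] states that $\mathcal D(x)\ge0$. To see this, note that the cylinder of $x$ on a large box has measure at most that of the output cylinder it determines. Take logarithms, divide by the volume and let the box grow.

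For i.i.d. symbols on the fundamental cube, equality of entropies gives
$$0\le\mathbb E\mathcal D\le CV\,\mathbb P(R>r). \tag{7.1}$$

### Proof of Theorem B

Fix a cube $F$ of side $n$. Write $x^w$ for $x$ with its symbols on $F$ replaced by $w\in\mathcal A^F$. Put
$$U(x)=\{u:R_u(x)\ge\operatorname{dist}(u,F)\}\supseteq F .$$
All the outputs $\phi(x^w)$ agree off $U(x)$, and so do the radii $R_u(x^w)$. Moreover,
$$\mathbb E|U\setminus F|\le\mathbb E[(n+2R)^d-n^d]=O(n^{d-1}). \tag{7.2}$$

*Weights are preserved.* Let $\mathcal D_N(x)$ be $\mathcal D$ for the periodic extension of $x$ from a centred cube of side $N$, with $r=\lfloor N/10\rfloor$. Since $\mathbb P(R>r)=o(r^{-d})$ and $\mathcal D\ge0$, (7.1) gives $\mathcal D_N(X)\to0$ in probability. The same holds for $X^w$, whose law has bounded density with respect to that of $X$.

Sites farther than $r$ from $F$ contribute equally to $\mathcal D_N(x)$ and $\mathcal D_N(x^w)$. For large $N$, the $r$-windows of all other sites lie in the fundamental cube. Since $U(x)$ is finite, the difference $\mathcal D_N(x^w)-\mathcal D_N(x)$ is therefore eventually equal to
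$$I_p(w)-I_p(x_F)-I_q(\phi(x^w)_U)+I_q(\phi(x)_U).$$
This quantity must vanish almost surely. So for almost every $x$ and all $w$,
$$q(\phi(x^w)_U)=c(x)\,p(w),\qquad c(x)=q(\phi(x)_U)/p(x_F). \tag{7.3}$$

*Injectivity.* For large cubes $F'$, equality of entropies gives
$$H(X_{F'}\mid Y)\le H(X_{F'}\mid Y_{F'})=H(Y_{F'}\mid X_{F'})=o(|F'|).$$
Tile $F'$ by translates of $F$. By the chain rule, the left side is at least $(|F'|/|F|)\,H(X_F\mid X_{F^c},Y)$. So this last conditional entropy is zero. Hence, for almost every $x$, the map $w\mapsto\phi(x^w)_U$ is injective.

*Counting.* Raise (7.3) to a real power $t$ and sum over $w$. By injectivity,
$$c(x)^t\,\beta_p(t)^{|F|}\le\beta_q(t)^{|U(x)|}.$$
By (7.2) and the law of large numbers, $|U|/|F|\to1$ and $|F|^{-1}\log c\to0$ in probability as $n\to\infty$. Hence $\beta_p(t)\le\beta_q(t)$.

The nonnegative function $\beta_q-\beta_p$ vanishes at $t=1$. So do its first two derivatives, by equality of entropies and Gabor's theorem. Its third derivative must therefore vanish too, which says that $\mu_3(p)=\mu_3(q)$.

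With codes in both directions we get $\beta_p=\beta_q$. Linear independence of exponentials then gives $p=q$ up to permutation. ∎

### Proof of Theorem C

We refine Gabor's moment comparison by centring. Take $N=10kr$, and divide the torus into $(10k)^d$ cubes of side $r$. For a cube $F$ of side $r$ in $\mathbb Z^d$, put
$$\Sigma_F=\sum_{u\in F}(I_q(Y_u)-h),\qquad \hat\Sigma_F=\sum_{u\in F}\big(\mathbf 1_{\{R_u\le r\}}I_q(Y_u)-h\big).$$
Then $\mathbb E|\Sigma_F-\hat\Sigma_F|=O(V^{1-s/d})$.

Both sums are $O(\sqrt V\log^2V)$, except with probability smaller than every power of $1/V$. For $\Sigma_F$ this is Hoeffding's inequality. For the difference, let $r_0=\lceil V^{1/(2d)}\rceil\le r$, and split $F$ into the $O(\sqrt V)$ residue classes modulo $2r_0+1$. Within a class, the events $\{R_u>r_0\}$ are independent, and their expected number is $O(1)$ because $s>d$. So, with the stated probability, at most $\log^2V$ of them occur in each class.

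On the torus, let $\Sigma^X=\sum_u(I_p(X_u)-h)$ and $\hat\Sigma=\sum_F\hat\Sigma_F$. Then $\Sigma^X-\hat\Sigma=\mathcal D\ge0$. For $j\le k$, (7.1) and the concentration bounds give
$$\big|\mathbb E(\Sigma^X)^j-\mathbb E\hat\Sigma^j\big|\le C(\sqrt V\log^2V)^{k-1}V^{1-s/d}+o(1)=o(V).$$

Expand $\hat\Sigma^j$ over $j$-tuples of cubes. In each coordinate direction, the $r$-neighbourhoods of such a tuple occupy at most $3k$ of the $10k$ slabs. Cutting the torus along unused slabs identifies the joint law of its sums with that of corresponding cubes in $\mathbb Z^d$. There, replacing each $\hat\Sigma_F$ by $\Sigma_F$ costs $o(V)$, by the same estimate. The $\Sigma_F$ of distinct cubes are independent.

Thus the $j$-th moments of a sum of $V$ independent copies of $I_p-h$, and of a sum of $V$ independent copies of $I_q-h$, differ by $o(V)$. If all lower moments of $I_p$ and $I_q$ agree, this difference is exactly $V(\mu_j(p)-\mu_j(q))$. Induction gives $\mu_j(p)=\mu_j(q)$ for all $j\le k$.

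Finally, two laws on a common set of at most $k+1$ points coincide if their first $k$ moments agree. The law of $I_p$ determines $p$ up to permutation. ∎
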